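# Dowlin's spectral sequence is functorial, and its differentials have length 1 mod 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tripp and Winkeler proved that the isomorphism types of the pages of Dowlin's spectral sequence, from Khovanov homology to knot Floer homology, are link invariants. We prove that the spectral sequence is canonically determined by a link diagram, and that every Khovanov cobordism map extends to it. We deduce that the differential $d_r$ vanishes unless $r\equiv 1\pmod 4$, and that Plamenevskaya's transverse invariant is a permanent cycle.

## 1. Introduction

We work over $\mathbb Q$. For a link diagram $\Gamma\subset S^2$, let $CKh(\Gamma)$ be the Khovanov complex for the Frobenius algebra $\mathbb Q[t][X]/(X^2-t)$, with gradings $h$, $q$ and $\delta=q-2h$. For a finite set $\mathbf p$ of marked points on $\Gamma$, let $CKh(\Gamma,\mathbf p)$ be the iterated mapping cone of the operators $X_p$, $p\in\mathbf p$. A single mark gives reduced homology $\overline{Kh}$. A single mark on an extra split circle gives ordinary unreduced homology.

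### Previous results

Dowlin [D] constructed a spectral sequence with $E_1=CKh(\Gamma,\mathbf p)$. With one mark on each component, it converges to $\widehat{HFK}$ of the mirror link (see also [BPRW]). It is built from an auxiliary partially singular braid, chosen in a class $\mathcal D^{\mathcal R}$. Dowlin showed that $d_r$ has $(h,q)$-degree $(r,2r-2)$ and vanishes for even $r$, and that $d_5\neq0$ for the torus knot $T(4,5)$.

The strongest invariance result I know of is that of Tripp and Winkeler [TW]: the isomorphism type of $E_r$ is a link invariant for $r\ge2$. Their proof compares one family of diagrams $I_n(\beta)\in\mathcal D^{\mathcal R}$ under Markov moves. They pose the problems of constructing transverse and concordance invariants from the pages.

Baldwin, Hedden and Lobb [BHL] proved functoriality for an axiomatic class of spectral sequences over $\mathbb F_2$. Their axioms require a spectral sequence canonically attached to a link diagram, which [TW] does not provide. Nahm [N] constructed another spectral sequence from Khovanov to knot Floer homology, over $\mathbb F_2$, and leaves its relation to Dowlin's open.

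### New results

**Theorem A.** Let $\mathbf p$ be any set of marks.

1. All diagrams in $\mathcal D^{\mathcal R}$ presenting $\Gamma$ give the *same* spectral sequence: the same subquotients $E_r$ of $CKh(\Gamma,\mathbf p)$ and the same maps $d_r$, for all $r\geq1$.
2. Consider a movie of births, deaths, saddles (orientable or not) and Reidemeister moves, performed away from the marks. Its Khovanov map on $E_2$ extends to a morphism of spectral sequences.
3. From $E_2$ on, the relatively graded spectral sequence is an invariant of the unoriented marked link.
4. The reduced spectral sequences satisfy $E_r(K\#K')\cong E_r(K)\otimes E_r(K')$ for $r\ge 2$, compatibly with $d_r$.

A morphism of spectral sequences is determined by its effect on $E_2$. So every page inherits the functoriality up to sign of Khovanov homology [BN].

**Theorem B.** For all $(\Gamma,\mathbf p)$, we have $d_r=0$ unless $r\equiv1\pmod4$.

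Thus $E_2=E_3=E_4=E_5$ for every link. Every nonzero differential has bidegree $(4k+1,8k)$, so the spectral sequence preserves $q$ modulo $8$. The modulus $4$ is optimal, by Dowlin's example $T(4,5)$.

**Theorem C.** Plamenevskaya's class $\psi$ of a closed braid, reduced or unreduced, is a cycle on every page. Its images $\psi_r\in E_r$, for $2\le r\le\infty$, are transverse invariants up to sign. (In the reduced case, one component is marked.)

Section 8 gives concordance invariants $s_r$ and an inequality for ribbon concordances. I do not determine whether $\psi_r$ and $s_r$ carry more information than $\psi$ and Rasmussen's $s$, or whether the pages distinguish knots with equal $Kh$ and $\widehat{HFK}$.

**Sources of ideas.** The maps in Section 3 adapt the relabeling and MOY maps of [TW]. Describing the non-local ideal as a saturation goes back to Gilmore [G]. Realizing Reidemeister maps through unlinks and saddles is the idea of [BHL]. Section 7 follows Baldwin [Ba] in spirit and uses Stošić's induction on torus links [St]. Theorem B was suggested by the operators $d_{a|b}$ of [CG], although its proof does not use them.

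## 2. The complex

### Definitions

A *diagram* $D$ is a closed braid on $N$ strands, numbered from left to right, with the leftmost strand outermost. It is a cyclic word in crossings $\sigma_i^{\pm1}$, *fixed* singular vertices $e_i$, and *free* singular vertices $f_i$. Dowlin's diagrams have no free vertices; as in [TW], we use them as a tool.

Let $R=\mathbb Q[U_e]$, with one variable for each edge. Put $X_e=(-1)^jU_e$ if $e$ lies on strand $j$. At a vertex or crossing $v$, let $a,b$ be the left and right outgoing edges, and $c,d$ the left and right incoming edges. Set
$$L(v)=U_a+U_b-U_c-U_d,\qquad L^+(v)=U_a+U_b+U_c+U_d .$$

A resolution $S=D_I$ replaces each crossing by its oriented smoothing or by a free vertex. The *non-local ideal* $\mathcal N(S)$ is generated by the binomials $\prod_{\rm out}U_e-\prod_{\rm in}U_e$. Here the products run over the intersections of $S$ with the boundary of a planar disc, which must not contain a chosen decorated edge on the leftmost strand. Put
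$$Q(S)=R/\big(\mathcal N(S)+(L(v):v\text{ free})\big),\qquad C(S)=Q(S)\otimes\Lambda[\theta_v:v\text{ fixed}],$$
$$d_0=\sum_{v\text{ fixed}}\big(L(v)\,\partial/\partial\theta_v+L^+(v)\,\theta_v\big).$$

The edge maps of the cube are the *unzip* $u:1\mapsto1$ and the *zip* $\zeta:1\mapsto U_b-U_c$:
$$\sigma_i=[f_i\xrightarrow{u}1],\qquad \sigma_i^{-1}=[1\xrightarrow{\zeta}f_i].$$
Each mark $p$ adds one more direction to the cube, with edge map $X_p$. Let $h$ be the height in the cube and $d_1$ the signed sum of the edge maps. The complex $C(D,\mathbf p)$ has differential $d_1+(-1)^hd_0$ and is filtered by $h$. This filtration gives Dowlin's spectral sequence.

Let $|D|$ be the link diagram obtained by replacing each singular vertex by a cap and a cup. We draw $\sigma_i$ so that its Khovanov $0$-resolution is the cap and cup; this absorbs Dowlin's mirror.

A diagram without free vertices lies in $\mathcal D^{\mathcal R}$ if every resolution $S$ is connected and the forms $L(v)$, for $v$ free in $S$, are a regular sequence on $R/\mathcal N(S)$.

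### Admissibility

An *unfolding* of $D$ replaces each crossing and each free vertex by one of the two reconnections $\{c\to a,\ d\to b\}$ and $\{c\to b,\ d\to a\}$. The result is an abstract graph on the fixed vertices, possibly with some vertexless circles. Call $D$ *admissible* if all its unfoldings are connected.

A word containing the *block* $e_1e_2\cdots e_{N-1}$ is admissible, since every directed path eventually enters the block.

Let $J(S)\subset R$ be generated by the *local relations*:

- $U_a-U_c$ and $U_b-U_d$ at smoothings;
- $U_aU_b-U_cU_d$ at all singular vertices;
- $L(v)$ at free vertices.

**Proposition 2.1.** Let $D$ be admissible and let $S$ be a resolution.

(a) The forms $L(v)$, for $v$ free in $S$, are a regular sequence on $R/\mathcal N(S)$ in any order.

(b) $Q(S)$ is the quotient of $R/J(S)$ by the elements that are killed by a monomial.

Moreover, $\mathcal D^{\mathcal R}$ is exactly the set of admissible diagrams without free vertices.

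*Proof.* Let $S$ be connected, with $V$ singular vertices, of which $m$ are fixed. We may assume $m\geq1$; otherwise $D$ is a single circle.

Introduce a variable $y_F$ for each of the $V+2$ faces, and map $U_e\mapsto y_{{\rm right}(e)}/y_{{\rm left}(e)}$. The kernel is generated by the binomials of integer circulations on the dual graph. A circulation is a sum of simple cycles without cancellation, so the binomials of simple cycles suffice.

A simple dual cycle is a simple closed curve transverse to $S$. After rerouting it in the unbounded face if necessary, it bounds a disc not containing the decorated edge. Hence the kernel is $\mathcal N(S)$.

So $R/\mathcal N(S)$ is the semigroup ring of the incidence matrix of the dual graph. This matrix is totally unimodular of rank $V+1$. The ring is therefore normal [Stu, Ch. 13], hence Cohen–Macaulay [H], of dimension $V+1$.

Let $Y$ be the set of complex points of $Q(S)$. At a free vertex, a point of $Y$ satisfies $\{U_a,U_b\}=\{U_c,U_d\}$. Thus $Y\subset\bigcup_GY_G$. Here $G$ runs over unfoldings, and $Y_G$ consists of the labelings of the edges of $G$ that satisfy $U_aU_b=U_cU_d$ at its $m$ vertices.

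The nowhere-zero labelings are the $\mathbb C^*$-valued circulations on $G$. They form a torus of dimension $m+\#\pi_0(G)$.

Now let $G$ be connected, so that it has $2m$ edges. Consider the labelings that vanish exactly on a set $Z\ne\emptyset$ of edges, and suppose $Z$ touches $k$ vertices. Each of these has an outgoing edge in $Z$, so $|Z|\ge k$. The other $m-k$ vertices impose independent monomial equations, because a proper subset of the rows of the incidence matrix of $G$ is independent. This stratum has dimension at most $2m-k-(m-k)=m$.

If $D$ is admissible, the $V-m$ forms $L(v)$ therefore cut the dimension from $V+1$ to $m+1$. This proves (a). It also shows that $Q(S)$ is Cohen–Macaulay, hence unmixed. Each locus $U_e=0$ has smaller dimension, so $U_e$ is a nonzerodivisor on $Q(S)$. After all variables are inverted, the relation of a disc is the product of the local relations inside it. This proves (b).

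Conversely, let $D\in\mathcal D^{\mathcal R}$ and let $S$ be its all-singular resolution. Then $\dim Y=m+1$, and $Y$ contains the torus of every unfolding $G$. So every $G$ is connected. ∎

Part (b) makes the construction local. In $R/J(S)$, the product $\Pi$ of the $N$ variables at one level of the braid is independent of the level, and the torsion in (b) is the $\Pi$-power torsion. Suppose we change a subword. Any map between the rings of local relations of the two subwords, linear over the boundary variables, then induces a map between the rings $Q$.

### The first page

If the resolution $\Gamma_I$ has $k$ circles, its Khovanov module is
$$\mathcal A(\Gamma_I)=\mathbb Q[X_1,\dots,X_k]/(X_i^2-X_j^2).$$
We use the following result.

**Theorem 2.2** (Dowlin [D, §§3.1, 4, 5]). For $D\in\mathcal D^{\mathcal R}$, there are isomorphisms of $R$-modules $H(C(D_I))\cong\mathcal A(|D|_I)$, where $X_e$ acts as the variable of the circle through $e$. The edge maps induce nonzero multiples of Khovanov's merge and split maps.

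The theorem applies to all admissible diagrams, since a free vertex is a resolution of a crossing.

The composite of two edge maps in Khovanov's cube is nonzero. So the multiples in Theorem 2.2 form a $\mathbb Q^*$-valued cocycle on the cube, and rescaling the vertices removes them. This identifies the homology cube of $D$ with the Khovanov cube of $|D|$.

An *arc* of $\Gamma$ is a component of the complement of its crossing points.

**Lemma 2.3.** An automorphism of the Khovanov cube that is linear over all arc variables is a scalar. The same holds after extending the ground field.

*Proof.* At each vertex it is multiplication by a unit of $\mathcal A(\Gamma_I)$. This is the coordinate ring of a reduced union of lines through the origin, so its units are constants. The constants agree because the edge maps are nonzero. ∎

A *presentation* of $\Gamma$ is a diagram $D$ together with an orientation-preserving homeomorphism of $S^2$ carrying $|D|$ to $\Gamma$. For an admissible presentation, the identification $E_1=CKh(\Gamma,\mathbf p)$ is unique up to one scalar. The presentation therefore determines subquotients $E_r$ of $CKh(\Gamma,\mathbf p)$ and maps $d_r$. Write $D\approx D'$ if two presentations determine the same data for every $\mathbf p$.

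## 3. Local moves

**Lemma 3.1** (cf. [TW, §3]). Suppose that freeing a fixed vertex $v$ of $D$ gives an admissible diagram $D'$. Then $D$ is admissible and $D\approx D'$.

*Proof.* Each unfolding of $D$ is a quotient of an unfolding of $D'$, so $D$ is admissible. By Proposition 2.1(a), $L(v)$ is a nonzerodivisor on $Q(D_I)$.

Setting $\theta_v=L(v)=0$ gives an $R$-linear surjection of cubes $C(D)\to C(D')$. At each vertex its kernel is contracted by $L(v)x+\theta_vy\mapsto\theta_vx$, where $x$ and $y$ do not involve $\theta_v$. So the map is an isomorphism on $E_1$, and it is a scalar there by Lemma 2.3. ∎

**Lemma 3.2.** Moving a mark along an arc of $\Gamma$ does not change the spectral sequence. Moving a mark $p$ through a crossing induces a filtered isomorphism, which is the identity on the target copy in the cone of $X_p$.

*Proof.* For the first claim we move the mark around the cap or cup of a vertex $v$. By Lemma 3.1 we may assume $v$ is fixed. The operators $\theta_v$ and $\partial/\partial\theta_v$ are $R$-linear null-homotopies of $L(v)$ and $L^+(v)$, and they commute with the edge maps. Hence $X_a\simeq X_b$ and $X_c\simeq X_d$. Such a homotopy $H$ gives an isomorphism of cones $(x,y)\mapsto(x,y\pm Hx)$, which is the identity on the associated graded complex.

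At a crossing, both $u\zeta$ and $\zeta u$ equal $U_b-U_c=U_d-U_a$. The reversed edge map therefore gives null-homotopies $H$ of $X_b+X_c$ and $X_a+X_d$. These lower $h$ by one. The cone direction raises $h$ by one, so $(x,y)\mapsto(-x,y\pm Hx)$ is a filtered isomorphism. ∎

Lemmas 2.3 and 3.2 give the following.

**Criterion.** Let $D,D'$ be admissible presentations of $\Gamma$. Let $g:C(D)\to C(D')$ be a map of unmarked cubes that is a quasi-isomorphism at each vertex. Suppose each arc of $\Gamma$ contains edges $e$ of $D$ and $e'$ of $D'$ with $gX_e=X_{e'}g$. Then $D\approx D'$.

**Digons.** Let $v$ be $e_i$ or $f_i$, and replace it by $vf_i$. This preserves admissibility. The local relations adjoin an inner edge variable $W$, subject to $(W-U)(W-U')=0$, where $U,U'$ belong to the outer edges of the new vertex. The forms $L(v)$ and $L^+(v)$ are unchanged. Displaying only the subword that changes, we have
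$$C(vf_i)=C(v)\oplus C(v)W .$$
Let $\iota$ be the inclusion of the first summand, and let $\epsilon$ take the coefficient of $W$. These are maps of cubes. By Lemma 2.3 they induce nonzero multiples of Khovanov's birth and death maps for the new circle.

Now consider four moves on words without free vertices.

- **(0)** Commute adjacent letters whose indices differ by at least $2$.
- **(1)** Add or remove a leftmost or rightmost strand that meets exactly one letter, that letter being an $e_i$.
- **(2)** $e_i\leftrightarrow e_ie_je_i$, where $|i-j|=1$.
- **(3)** $\sigma_i^{\pm1}e_je_i\leftrightarrow\sigma_j^{\mp1}e_i$ and $e_ie_j\sigma_i^{\pm1}\leftrightarrow e_i\sigma_j^{\mp1}$, where $|i-j|=1$.

Each changes $|D|$ by an evident isotopy of $S^2$, so it carries presentations of $\Gamma$ to presentations of $\Gamma$.

**Lemma 3.3.** Applied to an admissible word, the enlarging moves (1) and (2) give admissible words and preserve $\approx$. So does move (3), provided there is a block outside the affected subword.

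*Proof.* We apply the Criterion in each case.

*Move (1).* Each unfolding acquires a loop at a new vertex, so it stays connected. By Proposition 2.1(b), the new ring is $Q(D_I)[W]$, where $W$ belongs to the loop. The two halves of the subdivided edge have the same variable $U$. At the new vertex, $L=0$ and $L^+=2(U+W)$. So the new complex is the cone of an injective map with cokernel $C(D_I)$, and we project to this cokernel.

If the strand is added on the left, renumbering negates every $X_e$. To correct this, compose with the automorphism $(-1)^{j+k+z(I)}$ of the cube. Here $j$ is the polynomial degree, $k$ is the $\theta$-degree, and $z(I)$ is the number of crossings $\sigma_i^{-1}$ that are $1$-resolved in $I$. This automorphism commutes with $d_0$ and the edge maps, and anticommutes with every $X_e$.

*Move (2).* The word with $e_if_je_i$ is admissible. Indeed, in any unfolding the two fixed vertices are joined by an edge, and the third strand is either untouched or attached to them. By Lemma 3.1 it suffices to consider
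$$C(e_if_je_i)\xrightarrow{u}C(e_ie_i)\longrightarrow C(e_if_i)\xrightarrow{\epsilon}C(e_i),$$
where the middle map is that of Lemma 3.1. On homology this splits off a circle and then caps it, which is an isomorphism.

*Move (3).* The block allows us to free all singular vertices in the subword. Subscripts on $u$ and $\zeta$ indicate the first or middle position in $f_if_jf_i$. Put
$$g=\zeta_2\iota:C(f_i)\to C(f_if_jf_i),\qquad g'=\epsilon u_2:C(f_if_jf_i)\to C(f_i).$$
On homology these are a birth followed by a merge, and a split followed by a death. So both are quasi-isomorphisms.

Evaluating on $1$ gives $u_1\iota=\mathrm{id}$ and $\epsilon\zeta_1=\pm\mathrm{id}$. Maps at different positions commute, so $u_1g=\zeta_2$ and $g'\zeta_1=\pm u_2$. We obtain maps of cubes
$$(g,\mathrm{id}):\ \sigma_j^{-1}f_i=[f_i\to f_jf_i]\longrightarrow[f_if_jf_i\to f_jf_i]=\sigma_if_jf_i,$$
$$(\mathrm{id},\pm g'):\ \sigma_i^{-1}f_jf_i=[f_jf_i\to f_if_jf_i]\longrightarrow[f_jf_i\to f_i]=\sigma_jf_i .$$
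The reversed words are treated in the same way, using the last position instead of the first. ∎

## 4. Proof of Theorem A(1)

In this section, cyclic words have no free vertices and contain at least one letter $e_i$. The only admissible word with no $e_i$ is a single circle, and we first apply move (1) to it.

### Step 1: removing the admissibility constraint

An *inflation* of a cyclic word $w$ is an admissible word obtained from $w$ by enlarging moves (2). Inflations exist. Any $e_i$ can be enlarged until an $e_1$ appears, and this can be enlarged to $e_1e_2\cdots e_{N-1}\cdots e_2e_1$.

Any two inflations have a common enlargement. If they replace a letter $e_i$ by $xe_i$ and $e_iy$ respectively, replace it by $xe_iy$. By Lemma 3.3, all inflations of a presentation $w$ lie in one $\approx$-class, which we call $[w]$. If $w$ is admissible, this is its own class.

The class $[w]$ is invariant under all four moves.

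- For (2), this holds by definition.
- For (1), inflate the smaller word and apply Lemma 3.3.
- For (0) and (3), use (1) to add a new letter outside the affected subword. Inflate that letter until it contains a block. Move (0) now leaves the diagram unchanged, and Lemma 3.3 handles move (3).

It remains to connect any two presentations of $\Gamma$ by moves (0)–(3).

### Step 2: words for long diagrams

We compose tangles and words from right to left. Write $\sim$ for the equivalence generated by (0), (2) and (3) on non-cyclic words. Call a tangle *flat* if it has no crossings and no closed components. We use two standard facts.

**(TL)** [J, Ka] Every flat $(N,N)$-tangle is represented by a word in the $e_i$ in which $e_{N-1}$ occurs at most once. Two words representing the same flat tangle are related by (0) and (2).

**(PI)** [FY] Write tangle diagrams as products of cups $\cup_i$, caps $\cap_i$ and crossings. Planar isotopy is then generated by zigzag cancellations, exchanges of the heights of distant factors, and the relations
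$$\cap_i\sigma_{i+1}^{\pm1}=\cap_{i+1}\sigma_i^{\mp1},\qquad \sigma_{i+1}^{\pm1}\cup_i=\sigma_i^{\mp1}\cup_{i+1}.$$

Fix an odd $N\geq3$. For odd $n\le N$, define two flat tangles:

- $\alpha_n:n\to N$ adds cups at $(n+1,n+2),\dots,(N-1,N)$;
- $\pi_n:N\to n$ has caps at $(n,n+1),\dots,(N-2,N-1)$.

Then $\pi_n\alpha_n=1$, and $\alpha_n\pi_n$ is represented by
$$P_n=F_nF_n',\qquad F_n=e_{n+1}e_{n+3}\cdots e_{N-1},\qquad F'_n=e_ne_{n+2}\cdots e_{N-2}.$$

For a flat tangle $g:n\to n'$, let $\hat g$ be a word for $\alpha_{n'}g\pi_n$. For a crossing $\sigma$ on $n$ strands, let $\hat\sigma=\sigma P_n$. Since $\sigma$ commutes with $F_n$, and $F_nF_n'F_n\sim F_n$, we have $P_n\sigma P_n\sim\sigma P_n$. Thus every elementary tangle $g:n\to n'$ satisfies
$$P_{n'}\hat g\sim\hat g\sim\hat gP_n .\tag{4.1}$$

A *long diagram* is a $(1,1)$-tangle diagram $T$. If its widths are at most $N$, let $\hat T$ be the product of the words of its factors. Its closure presents the closure of $T$.

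**Lemma 4.1.** For large $N$, every planar isotopy from $T$ to $T'$ is realized by an equivalence $\hat T\sim\hat T'$.

*Proof.* We check the relations (PI). Relations without crossings follow from (TL). The exchange of two crossings follows from (0) and (4.1).

Put $A_i=e_{n-1}\cdots e_{i+1}e_i$, and let $A_i^*$ be the reversed word. For caps and cups between widths $n$ and $n-2$, (TL) gives
$$\hat\cap_i\sim A_iP_n,\qquad \hat\cup_i\sim A_i^*e_{n-2}P_{n-2}.$$
By (4.1), the relations with a cap reduce to the following, for either sign of the crossing:
$$A_i\sigma_k\sim\sigma_kA_i\ \ (k\le i-2),\qquad A_i\sigma_k\sim\sigma_{k-2}A_i\ \ (k\ge i+2),\qquad A_i\sigma_{i+1}\sim A_{i+1}\sigma_i^{-1}.\tag{4.2}$$
The first is move (0) and the third is move (3). The second follows from
$$e_ke_{k-1}e_{k-2}\sigma_k\sim e_ke_{k-1}\sigma_ke_{k-2}\sim e_k\sigma_{k-1}^{-1}e_{k-2}\sim e_k\sigma_{k-2}e_{k-1}e_{k-2}\sim\sigma_{k-2}e_ke_{k-1}e_{k-2}.$$

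The relations with a cup follow from the reverses of (4.2), together with
$$A_i^*e_{n-2}\sigma_kP_{n-2}\sim A_i^*\sigma_ke_{n-2}P_{n-2}\qquad(k\le n-3).$$
To prove this, note that $A_i^*$ ends with $e_{n-1}$ and $P_{n-2}$ begins with $e_{n-1}$. This letter commutes with $\sigma_k$, so move (2) reduces both sides to the same word.

In each relation, every part of the tangle is connected to its boundary. The resulting matching of crossings and arcs is therefore the one induced by the isotopy. ∎

### Step 3: cutting a cyclic word

Cut a cyclic word on $n$ strands at some level, obtaining a word $w$. Let $\nu:1\to2n-1$ add $n-1$ nested cups on the right, and let $\nu^*$ be the corresponding nested caps. Then $T_w=\nu^*w\nu$ is the long diagram obtained by closing all strands of $w$ except the first.

**Lemma 4.2.** For odd $N\ge2n-1$, the cyclic words $w$ and $\hat T_w$ are related by moves (0)–(3).

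*Proof.* By (4.1), $\hat T_w\sim\widehat{\nu^*}\,w\,\hat\nu$. Cyclically this is $wY$, where $Y$ represents the flat tangle $\alpha_{2n-1}\nu\nu^*\pi_{2n-1}$.

Closing the last $N-(2n-1)$ strands of $Y$ gives $\nu\nu^*$. Closing $n-1$ more gives the identity on $n$ strands. No closed component appears at any stage.

By (TL), choose a word for $Y$ containing $e_{N-1}$ at most once. It occurs exactly once, since otherwise closing the last strand would create a circle. Deleting it is move (1), and it replaces $Y$ by its partial closure. Repeat until only $w$ remains. These steps do not disturb the box containing $w$. ∎

### Step 4: changing the cut

Let $\vec p$ be a directed point on an arc of $\Gamma$, considered up to sliding along that arc. Call a presentation *based at* $\vec p$ if $\vec p$ lies on its leftmost strand and points along the braid.

Cut two presentations based at $\vec p$ at that point. The resulting long diagrams are planar isotopic, compatibly with their identifications with $\Gamma$, because a homeomorphism of a disc fixing the boundary is isotopic to the identity. By Lemmas 4.1 and 4.2, the two presentations have the same class. Call it $[\vec p\,]$.

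Apply move (1) on the left at $\vec p$. The new strand lies on the same arc of $\Gamma$ and runs in the opposite direction. So reversing $\vec p$ does not change $[\vec p\,]$.

Suppose $\vec p$ and $\vec p\,'$ have the same face on their left. Cut at $\vec p$, and pull $\vec p\,'$ through that face until it is the leftmost point of some level of the long diagram $T$. Then $\hat T$ is based at both points, so $[\vec p\,]=[\vec p\,']$.

The dual graph of $\Gamma$ is connected, so these two operations connect all directed points. This proves Theorem A(1). ∎

## 5. Proof of Theorem B

Choose an admissible presentation $D$ of $\Gamma$ with $N$ odd. Let $D^\dagger$ be the same graph in $S^2$ with all orientations reversed. After rotating the sphere, it is a closed braid, in which strand $j$ has become strand $N+1-j$. It is another admissible presentation of $\Gamma$. By Theorem A(1),
$$d_r^\dagger=d_r .\tag{5.1}$$

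We now compare the two complexes directly. Reversal exchanges the labels $a\leftrightarrow d$ and $b\leftrightarrow c$. By Proposition 2.1(b), the rings $Q(D_I)$ are unchanged. So are the variables $X_e$, the forms $L^+(v)$ and the unzips. The forms $L(v)$ and the zips change sign.

Extend scalars to $\mathbb Q(\mathbf i)$, where $\mathbf i^2=-1$. Let $\Phi:C(D,\mathbf p)\to C(D^\dagger,\mathbf p)$ multiply the part of $\theta$-degree $k$ at vertex $I$ by $(-1)^{z(I)}\mathbf i^k$, with $z(I)$ as in Lemma 3.3. Conjugation by $\Phi$ multiplies $\theta_v$ by $\mathbf i$ and $\partial/\partial\theta_v$ by $-\mathbf i$. Hence
$$\Phi d_0=\mathbf i\,d_0^\dagger\Phi,\qquad \Phi d_1=d_1^\dagger\Phi .$$
So $\Phi$ induces an $R$-linear isomorphism of homology cubes. By Lemma 2.3, it acts on $E_1$ as a nonzero scalar.

A class on $E_r$ is represented by $x_0,\dots,x_{r-1}$, in consecutive heights, with $d_0x_0=0$ and $d_1x_j=\pm d_0x_{j+1}$. The signs depend only on the heights, and $d_r[x_0]=[d_1x_{r-1}]$. The elements $\mathbf i^j\Phi x_j$ satisfy the same equations for $D^\dagger$. Therefore
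$$d_r^\dagger\Phi=\mathbf i^{\,r-1}\Phi d_r .$$
Since $\Phi$ is a scalar on every page, (5.1) gives $d_r=\mathbf i^{\,r-1}d_r$. Thus $d_r=0$ unless $4\mid r-1$. ∎

## 6. Connected sums and cobordisms

### Connected sums

By Sections 4 and 5, any directed point of $\Gamma$ can be put on the leftmost strand, or on the rightmost strand, of an admissible presentation with an odd number of strands.

Take such a presentation $D$ with the point on the right, and a presentation $D'$ of another diagram with its point on the left. Let $D\#D'$ be the concatenation of the two words, sharing that one strand. Its unfoldings are connected sums, along edges, of connected Eulerian graphs. Such graphs have no bridges, so $D\#D'$ is admissible.

**Lemma 6.1.** Let $X$ be the variable of the chosen point. With the usual Koszul signs,
$$C(D\#D')\cong C(D)\otimes_{\mathbb Q[X]}C(D')$$
as filtered complexes. The same holds with marks on $D$.

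*Proof.* After inverting all variables, the product of the local relations in $D$ equates the variables of the two connecting edges. So $Q(D_I\#D'_{I'})$ and $Q(D_I)\otimes_{\mathbb Q[X]}Q(D'_{I'})$ have the same localization.

Each tensor factor is nonnegatively graded and $X$-torsion-free, hence free over $\mathbb Q[X]$. So every edge variable is a nonzerodivisor on the tensor product. By Proposition 2.1(b), the two rings agree. The differentials agree by definition. ∎

The complexes $C(D)$ and their first pages are free over $\mathbb Q[X]$. So the projection from the cone of $X$ to $C(D)/X$ is an isomorphism on $E_2$. Reducing Lemma 6.1 modulo $X$ and applying the Künneth theorem over $\mathbb Q$ proves Theorem A(4).

### Morse moves

Call a map on $E_2$ *compatible* if it extends to a morphism of spectral sequences. Composites and scalar multiples of compatible maps are compatible. Planar isotopies are compatible by Theorem A(1), which also lets us choose a convenient presentation for each move.

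*Saddles.* Insert a crossing whose $0$- and $1$-resolutions are the source and target of the saddle, and choose an admissible presentation. Its two faces are admissible presentations of the source and target. The edge map between them is a map of cubes, and it induces the saddle map on $E_1$.

*Births and deaths.* Choose an admissible presentation with $N\geq2$ in which the relevant face is to the left of the first strand. It contains a letter $e_1$. Use the digon maps $\iota$ and $\epsilon$ at that letter. We assign $\mathbb Q[t]$ to the empty diagram. Maps between it and a crossingless circle are compatible because both have zero differentials.

### Reidemeister moves

**Lemma 6.2.** Let $\mathcal U$ be an unlink diagram placed in a face of $\Gamma$. Let $z\in CKh(\mathcal U)$ be a homogeneous cycle, and let $\varphi:CKh(\mathcal U)\to\mathbb Q[t]$ be a homogeneous $\mathbb Q[t]$-linear cocycle. Then the maps $x\mapsto x\otimes z$ and $x\otimes y\mapsto\varphi(y)x$ are compatible.

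*Proof.* Write $\Gamma\sqcup\mathcal U=\Gamma\#(O\sqcup\mathcal U)$, where $O$ is a circle. By Lemma 6.1, its complex is $C(D,\mathbf p)\otimes_{\mathbb Q[X]}C'$, where $C'$ is a complex for $O\sqcup\mathcal U$.

The pages $E_0,E_1,E_2$ of $C'$ are free over $\mathbb Q[X]$, and $E_2$ lies in a single homological degree. By the universal coefficient theorem, the corresponding pages of $\operatorname{Hom}_{\mathbb Q[X]}(C',\mathbb Q[X])$ are their duals. Both spectral sequences therefore collapse at $E_2$.

It follows that $1\otimes z$ is the leading term of a cycle of $C'$. Likewise $\mathrm{id}\otimes\varphi$ is the leading term of a $\mathbb Q[X]$-linear cocycle on $C'$. Tensoring with these gives filtered chain maps that induce the stated maps up to sign. ∎

Consider a Reidemeister move that replaces a $k$-strand tangle $T$ by $T'$, and let $T_0$ be the rest of the diagram. Write $\overline T$ for the reflection of $T$. Both $\overline T\cup T'$ and $T\cup\overline T$ are diagrams of $k$-component unlinks. Define a movie $\Sigma$, supported in a small unmarked disc around $T$:

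1. Create $\overline T\cup T'$ beside $T$, by $k$ births and Reidemeister moves.
2. Use $2k$ nested saddles, one for each endpoint of $T$, to pass from $(T_0\cup T)\sqcup(\overline T\cup T')$ to $(T_0\cup T')\sqcup(T\cup\overline T)$.
3. Remove $T\cup\overline T$, by Reidemeister moves and $k$ deaths.

Stages 1 and 3 are compatible by Lemma 6.2, and stage 2 consists of saddles. So the map of $\Sigma$ is compatible.

Each strand of $T$ lies on one component of the local surface. That component has one birth, two saddles and one death, so it is a disc. Hence $\Sigma$ induces a map $[T]\to[T']$ of bidegree $(0,0)$ between Bar-Natan's tangle complexes.

Up to homotopy, the space of such maps is one-dimensional, spanned by the Reidemeister equivalence $\rho$. Indeed, $T$ is isotopic to a braid, braids act invertibly, and the degree-zero endomorphisms of a flat tangle are scalars; see [BN, §8]. So the map of $\Sigma$ is homotopic to $\lambda\rho$ for some $\lambda\in\mathbb Q$. The homotopy is local, so it commutes with the operators $X_p$ of the marks.

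Globally, $\Sigma$ is a concordance. A concordance sends Lee's canonical generators to nonzero multiples of canonical generators [R, §4]. Thus $\lambda\ne0$, and $\rho$ is compatible. This proves Theorem A(2).

Two diagrams of the same unoriented marked link differ by Reidemeister moves away from the marks and by passages of marks through crossings. So Theorem A(3) follows from A(2) and Lemma 3.2. ∎

## 7. Proof of Theorem C

Let $s_i$ denote the usual positive braid generators. For a marked closed braid, the reduced class $\psi$ is represented in the oriented resolution by labeling every unmarked circle $X$ [P]. The unreduced class is the special case in which the mark lies on an extra split strand.

### A vanishing result for torus knots

For a diagram with $c$ crossings, give a reduced generator at vertex $I$ the grading
$$\delta'=\tfrac c2-|I|+\#\{1\text{'s}\}-\#\{X\text{'s}\},$$
counting the labels of the unmarked circles. This equals $\delta-\tfrac12\mathrm{writhe}$, so it is invariant under framed isotopy.

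Let $\mu(\Gamma)$ be the largest value of $\delta'$ in $\overline{Kh}(\Gamma)$, over all positions of the mark. Changing the framing by $w$ changes $\mu$ by $-w/2$. Adding a split circle increases $\mu$ by at most $1$. In the skein exact sequence
$$\overline{Kh}(\Gamma_1)\to\overline{Kh}(\Gamma)\to\overline{Kh}(\Gamma_0),\tag{7.1}$$
both maps lower $\delta'$ by $\frac12$.

If $\Gamma$ is connected and its all-$0$ resolution has $k$ circles, there is the standard bound
$$\mu(\Gamma)\le c/2-k+1.\tag{7.2}$$
To prove it, apply (7.1) inductively at a crossing whose two resolutions are both connected. If there is no such crossing, $\Gamma$ is an unknot with kinks, and equality holds.

For a connected closed positive $n$-braid, define the *depth* of a class to be $\frac12(c/2-n+1-\delta')$. The class $\psi$ has $h=0$ and depth $0$. Each $d_r$ raises depth by $1$.

**Lemma 7.1.** For $n\ge4$, the depth-one part of $\overline{Kh}(T(n,n+1))$ is supported in homological degrees $4$ and $7$.

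*Proof.* The homology $\overline{Kh}(T(4,5))$ has one generator in each of the bidegrees
$$(0,12),\ (2,16),\ (3,18),\ (4,18),\ (5,22),\ (6,20),\ (7,24),\ (8,24),\ (9,26);$$
see [D, Figure 1]. Depth one means $\delta=10$, so the case $n=4$ holds.

Let $n\geq5$. Put $\gamma=s_1\cdots s_{n-1}$ and $\eta=s_1\cdots s_{n-3}$. Pass from $\gamma^{n+1}$ to $\gamma^{n-1}$ by repeatedly deleting the last letter $s_i$. At each step, the map $\overline{Kh}(\Gamma)\to\overline{Kh}(\Gamma_0)$ preserves $h$ and depth. Its kernel comes from $\Gamma_1$, where that letter is replaced by $\cup_i\cap_i$.

To simplify $\Gamma_1$, pull the cap through the full twist. This gives $\cap_i\gamma^n=\eta^{n-2}\cap_i$, with framing change $-2$. We also use
$$\gamma^{n-1}s_1\cdots s_{i-1}=\gamma^ns_{n-1}^{-1}\cdots s_i^{-1}.$$
The tangles $\cap_is_{i-1}\cup_i$ and $s_i^{-1}\cup_i$ each contain a positive kink, and $\cap_is_{i+1}^{-1}\cup_i$ contains a negative kink.

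So $\Gamma_1$ is framed isotopic to a connected closed positive $(n-2)$-braid with $c'$ crossings, with framing changed by $w$, together with $o$ split circles:

| $\Gamma$ | braid for $\Gamma_1$ | $c-c'$ | $w$ | $o$ |
|---|---|---|---|---|
| $\gamma^ns_1\cdots s_i$, $2\le i\le n-1$ | $\eta^{n-2}s_1\cdots s_{i-2}$ | $4n-4$ | $-1$ | $0$ |
| $\gamma^ns_1$ | $\eta^{n-2}$ | $4n-5$ | $-2$ | $1$ |
| $\gamma^n$ | $\eta^{n-2}$ | $4n-6$ | $-1$ | $1$ |
| $\gamma^{n-1}s_1\cdots s_i$, $1\le i\le n-2$ | $\eta^{n-3}s_1\cdots s_{i-1}$ | $4n-7$ | $-2$ | $0$ |

By (7.2), $\mu(\Gamma_1)\le c'/2-n+3-w/2+o$. So every class in the kernel satisfies
$$2\cdot\text{depth}\ \ge\ \tfrac12(c-c'+w-3)-o\ \ge\ 2n-6\ \geq\ 4 .$$
Each map is therefore injective in depth one.

The closure of $\gamma^{n-1}$ is $T(n-1,n)$. Both of its standard braid presentations give depth $\frac12\big((n-1)(n-2)-\delta\big)$. The lemma follows by induction. ∎

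### The class is a permanent cycle

For $T(n,n+1)$, the class $d_r\psi$ has depth one and homological degree $r$. It vanishes for $r\ne4,7$ by Lemma 7.1, and for $r=4,7$ by Theorem B.

Let $\beta$ be any braid word, and let $\beta^+$ be obtained by deleting its negative letters. For large $n$, $\beta^+$ is obtained from $\gamma^{n+1}$ by deleting letters and then discarding unused strands. Each of the following maps sends $\psi$ to $\pm\psi$:

- the projection to a $0$-face of the cube, which deletes a positive crossing;
- the death of an unused unmarked strand;
- the inclusion of a $1$-face, which inserts a negative crossing.

Faces of admissible presentations are admissible presentations. So the first and third maps are induced by filtered maps that commute with the differential up to sign. The second is compatible by Theorem A(2). All three preserve permanent cycles, so $\psi(\beta)$ is a permanent cycle.

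### Invariance

Transversely isotopic closed braids differ by braid isotopies and positive stabilizations. The corresponding Reidemeister chain maps preserve Plamenevskaya's unreduced cycle up to sign [P, Theorem 1 and Lemma 1]. When performed away from $p$, they restrict to the reduced complex $X_p\cdot(CKh/t)$, where that cycle represents the reduced class. By Theorem A(2), they preserve $\pm\psi_r$.

It remains to move the mark through a crossing. Number the Seifert circles in order, and put $V_j=(-1)^jX_j$. In the oriented resolution of $CKh$, let
$$\psi^-=\prod_{j\ne j_0}(V_j+V_{j_0}).$$
View it as a function on the union of the lines $V_j=\pm V_{j_0}$. It equals $(2V_1)^{n-1}$ on the line where all $V_j$ agree, where $n$ is now the number of strands of $\beta$. It vanishes on the other lines.

So $\psi^-$ is independent of $j_0$. It is also a cycle, since merging adjacent circles sets $V_j=-V_{j+1}$. Taking $j_0$ to be the marked circle shows that $\pm\psi$ is represented by $\psi^-$ in the target copy of the cone of $X_p$. The isomorphism of Lemma 3.2 fixes this representative. This proves Theorem C. ∎

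For a transverse knot $K$, the reduced class $\psi_\infty$ is thus a transverse invariant in the associated graded space of $\widehat{HFK}$ of the mirror of $K$.

## 8. Concordance

For a knot $K$, the unmarked pages $E_r(K)$ are finitely generated bigraded $\mathbb Q[t]$-modules. Define $s_r(K)+1$ to be the largest $q$-degree of a homogeneous non-torsion element of $E_r(K)$. Then $s_2$ is Rasmussen's invariant $s$ [Kh]. We have $s_r\geq s_{r+1}$, and Theorem B gives $s_2=\dots=s_5$.

**Corollary 8.1.** If $K$ and $K'$ cobound a connected oriented surface of genus $g$ in $S^3\times[0,1]$, then $|s_r(K)-s_r(K')|\le2g$ for $2\le r\le\infty$. In particular, each $s_r$ is a concordance invariant, and $|s_r|\le2g_4$.

*Proof.* After inverting $t$, the page $E_2$ is Lee homology. This is nonzero and lies in degree $h=0$, so the localized spectral sequence collapses. The cobordism map has $q$-degree $-2g$ and is an isomorphism after inverting $t$ [R, §4]. By Theorem A(2), the same holds on $E_r$. Hence $s_r(K')\ge s_r(K)-2g$. Reversing the cobordism gives the other inequality. ∎

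**Corollary 8.2.** Suppose there is a concordance from $K_0$ to $K_1$ without local maxima. Then the reduced spectral sequence of $K_0$ is a direct summand of that of $K_1$, from $E_2$ on. In particular,
$$\dim\overline{Kh}(K_0)-\dim\widehat{HFK}(K_0)\ \le\ \dim\overline{Kh}(K_1)-\dim\widehat{HFK}(K_1).$$

*Proof.* Straighten an ascending arc on the concordance, so that its movie avoids a mark $p$. The concordance followed by its reverse induces $\pm\mathrm{id}$ on unreduced Khovanov homology [LZ]. Its chain map is $\mathbb Q[X_p]$-linear, so by the graded Nakayama lemma it is also an isomorphism on reduced homology.

Theorem A(2) now makes the spectral sequence of $K_0$ a retract of that of $K_1$. Each side of the inequality is twice the sum of the ranks of the differentials $d_r$, $r\ge2$. ∎
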